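\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\be}{\beta}
\newcommand{\al}{\alpha}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\operatorname{Var}}
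\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\osc}{\operatorname{osc}}

\title[Spectral gaps for Riesz gases]{Sharp spectral gaps for Riesz gases at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the bottom of the spectrum of the overdamped Langevin dynamics of the Riesz gas with interaction \(|x|^{-s}\), \(d-2<s<d\), in every dimension \(d\ge2\). The gas consists of \(N\) indistinguishable particles on a torus of volume \(N=L^d\), at a small inverse temperature \(\be\) that does not depend on \(N\). We prove that the spectral gap is \(c_s\be(2\pi/L)^{s+2-d}(1+O(N^{-\delta}))\), with an explicit constant \(c_s\), and that all rescaled eigenvalues converge to those of a fractional Ornstein--Uhlenbeck process. In mean-field units this is a Poincar\'e inequality, uniform in the particle number, at inverse temperatures that diverge like \(N^{1-s/d}\). The main ingredients are a Bochner inequality that gains from the long-range repulsion, and an instability of crowded configurations under random stirring.
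\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{The model}
Fix \(d\ge2\) and \(d-2<s<d\). Let \(\T=(\R/L\Z)^d\) with \(L=N^{1/d}\), so that \(N\) particles have density one. We study the dynamics
\begin{equation}\label{eq:sde}
 \dd X_i=-\be\sum_{j\ne i}\nabla g(X_i-X_j)\dd t+\sqrt2\dd B_i,\qquad i=1,\dots,N,
\end{equation}
where the \(B_i\) are independent Brownian motions and \(g\) is the periodic Riesz potential. It has mean zero, behaves like \(|x|^{-s}\) at the origin, and has Fourier coefficients
\[
 \hat g(k)=c_s|k|^{s-d},\qquad k\in\tfrac{2\pi}L\Z^d\setminus\{0\},\qquad
 c_s=\frac{2^{d-s}\pi^{d/2}\,\Gamma(\frac{d-s}2)}{\Gamma(\frac s2)}.
\]
The case \(d=2\), \(s=1\) is the classical two-dimensional electron gas. The equilibrium measure and the Dirichlet form are
\[
 \mu(\mathrm dX)=\mathcal Z^{-1}\ee^{-H(X)}\dd X,\qquad H=\be\sum_{i<j}g(x_i-x_j),\qquad
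 \cE(F)=\int|\nabla F|^2\dd\mu .
\]
We close \(\cE\) on permutation-invariant Lipschitz functions. The associated operator is \(\cL=-\Delta+\nabla H\cdot\nabla\), and we write \(0=\lambda_0\le\lambda_1\le\cdots\) for its min--max values. Thus \(\lambda_1\) is the unlabelled spectral gap.

Quantifying the relaxation of Coulomb and Riesz dynamics is a basic problem in the subject; see \cite{Serfaty}. Becker and Menegaki \cite{BM} proved a gap uniform in \(N\) for Coulomb gases, and raised the question of Riesz potentials. Their result concerns the mean-field regime, where the total interaction felt by one particle stays bounded. We treat the thermodynamic limit, where it is of order \(\be L^{d-s}\).

Put
\[
 \al=\frac{d-s}2\in(0,1),\qquad z=s+2-d=2-2\al,\qquad
 \omega_*=c_s\be\Big(\frac{2\pi}L\Big)^z .
\]
Let \(0=E_0<E_1\le E_2\le\cdots\) list, with multiplicity, the numbers \(\sum_{q\in\Z^d\setminus\{0\}}n_q|q|^z\), where \((n_q)\) ranges over finitely supported families of nonnegative integers. In particular \(E_1=\dots=E_{2d}=1\). These are the eigenvalues of the Ornstein--Uhlenbeck process with drift \(-(-\Delta)^{z/2}\) on mean-zero fields over \((\R/2\pi\Z)^d\).

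\begin{theorem}\label{thm:main}
For every \(d\ge2\) and \(s\in(d-2,d)\) there are \(\be_0,\delta>0\) such that, for every fixed \(\be\in(0,\be_0]\) and every \(j\ge1\),
\begin{equation}\label{eq:main}
 \lambda_j=c_s\be\Big(\frac{2\pi}L\Big)^{s+2-d}\big(E_j+O(N^{-\delta})\big)\qquad\text{as }N\to\infty .
\end{equation}
In particular, all symmetric \(F\) satisfy
\[
 \Var_\mu(F)\le\frac{1+O(N^{-\delta})}{c_s\be}\Big(\frac L{2\pi}\Big)^{s+2-d}\int|\nabla F|^2\dd\mu ,
\]
and the constant is asymptotically optimal.
\end{theorem}

The gas therefore relaxes in time \(L^z\), faster than the diffusive time \(L^2\). For the two-dimensional electron gas, \(\lambda_1\sim4\pi^2\be/L\).

\begin{remark}[Mean-field units]
Rescale to the unit torus, and rescale time so that the drift is \(-N^{-1}\sum_j\nabla g(X_i-X_j)\), as in \cite{BM}. The inverse temperature becomes \(\be N^{1-s/d}\). Theorem~\ref{thm:main} says that the gap of this dynamics converges to the positive constant \(c_s(2\pi)^z\). The restriction to symmetric functions is necessary: the test function \(\cos(k\cdot x_1)\) shows that the labelled gap of \eqref{eq:sde} is at most \((2\pi/L)^2\ll\omega_*\).
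\end{remark}

\subsection{Our strategy}
For small \(k\), the density mode \(\sum_i\ee^{\mathrm ik\cdot x_i}\) is an approximate eigenfunction with eigenvalue \(|k|^2(1+\be\hat g(k))\). This explains \eqref{eq:main}. The work lies in showing that nothing else is slow.

Neither step of \cite{BM} is available here. Dobrushin tensorization treats the interaction as a loss, whereas the repulsion is what improves \(L^{-2}\) to \(L^{-z}\). Moreover \(\Delta g>0\) away from the origin, which is the unfavourable sign in the Witten Laplacian. This matters because a spectral gap sees every configuration, however unlikely. Dense clumps are strongly coupled at any temperature, and we must show that they are not metastable. We proceed in four steps.

First, we study the dynamics that resamples one particle at a time. Its Bochner identity contains the kernel \(1-\ee^{-\be g}\), which is positive definite up to an error of size \(\be\). A one-site estimate, valid for every position of the other particles, absorbs this error. The result is a variance bound in which a wave of frequency \(k\) costs only \((1+\be\hat g(k))^{-1}\).

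Second, we remove crowded configurations. We average the Hessian of \(H\) over random incompressible eddies. If the average is markedly negative at some scale, the configuration can escape downhill. If it is not, the smoothed density is an approximate subsolution for \((-\Delta)^{z/2}\) at every scale, and hence bounded.

Third, we compare resampling with diffusion. A particle is carried across the torus inside a small cavity that keeps the other particles away. Together these steps give \(\lambda_1\ge L^{-z-o(1)}\).

Finally, we condition on a noisy observation of the lowest \(N^{c}\) density modes. This improves the gap by a power of \(N\), so every slow function is close to a function of the observation. The law of the observation is almost Gaussian, and the min--max principle gives \eqref{eq:main}.

\subsection{Some state of the art}
We refer to \cite{Lewin,Serfaty} for background, and to Peilen and Serfaty \cite{PS} for equilibrium local laws and fluctuations in our range of exponents.

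In the mean-field regime, the uniform gap of \cite{BM} holds for confined Coulomb gases at weak coupling. Rosenzweig \cite{Ros} proved a uniform logarithmic Sobolev inequality for the planar Coulomb gas at every mean-field temperature, and announced Poincar\'e inequalities for \(s\le d-2\). Guillin, Liu, Nectoux and Wu \cite{GLNW} obtained explicit constants and logarithmic Sobolev inequalities for weakly coupled Coulomb gases on the torus.

At fixed microscopic temperature, the results known to us rely on special structure. In dimension one the energy is convex on ordered configurations; see Chafa\"i and Lehec \cite{CL} and Boursier \cite{Bou}. For the planar logarithmic gas, Chafa\"i \cite{Cha} and Suzuki \cite{Suz} found the unlabelled gap at \(\be=2\) by holomorphic methods, and Boursier and Lebl\'e \cite{BL} proved Poincar\'e inequalities for \(0<\be\le2\). We know of no earlier determination of the order of the gap for \(d\ge2\) and \(d-2<s<d\) in this regime. The short-range analogue is the \(L^{-2}\) gap of Lu and Yau for lattice gases \cite{LY}.

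Several of our tools have precedents. Bochner identities for continuum jump dynamics are due to Kondratiev and Lytvynov \cite{KL} and to Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. Kondratiev, Kuna and Ohlerich \cite{KKO} observed that positive definiteness of \(1-\ee^{-\be g}\) yields a gap. Our one-site estimate is a nonlocal form of Thoma's isotropic averaging \cite{Tho}. The decay of Riesz energies under random incompressible flows is known for the Kraichnan model \cite{CDG,GGM}. The final conditioning is in the spirit of the two-scale method \cite{GOVW} and of localization schemes \cite{CE}. The use of approximate eigenfunctions in Stein's method follows \cite{LLW}.

\subsection{Notation}
Throughout, \(\be\) is fixed and \(N\) is large. Constants \(C,c>0\), and those implicit in \(\lesssim\) and \(\asymp\), may depend on \(d,s,\be\). Exponents of \(N\), \(L\) and \(K\) depend only on \(d,s\). On \(\T\), \(|x|\) is the distance to the origin, \(\langle x\rangle=(1+|x|^2)^{1/2}\), and \(\hat f(k)=\int_\T f\ee^{-\mathrm ik\cdot x}\dd x\). We write \(x_{ij}=x_i-x_j\), \(\nu=\sum_i\delta_{x_i}\) and \(|\nabla|=(-\Delta)^{1/2}\). Unless stated otherwise, \(\E\) and \(\|F\|\) refer to \(\mu\), and \(F\) is symmetric and Lipschitz. By scaling,
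\[
 |\nabla^j(g-|x|^{-s})|\le C_jL^{-s-j}\quad\text{on }[-L/2,L/2]^d .
\]

For \(0<a<2\) the kernel \(P_t\) of \(\ee^{-t|\nabla|^a}\) on \(\R^d\) satisfies \cite{BG,BJ}
\begin{equation}\label{eq:stable}
 P_t(x)\asymp t\,(t^{1/a}+|x|)^{-d-a},\qquad |\nabla P_t|\lesssim t^{-1/a}P_t .
\end{equation}
Periodizing gives the same bounds on \(\T\) for \(t^{1/a}\le L\). We write \(p_t\) for this kernel when \(a=2\al\), and \(q_t\) when \(a=z\).

\subsection{Organisation of the paper}
Section~\ref{sec:onesite} contains the one-site and two-site estimates, and Section~\ref{sec:bochner} the variance bound. Section~\ref{sec:crowd} removes crowded configurations. Section~\ref{sec:move} compares resampling with diffusion. Section~\ref{sec:proof} identifies the slow functions and proves Theorem~\ref{thm:main}.

\section{Uniform Riesz one-site estimate}\label{sec:onesite}

\subsection{Density modes and tilted measures}
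For \(k\ne0\) set \(S(k)=(1+\be\hat g(k))^{-1}\), and let \(S(0)\) be the value of \(S\) at \(|k|=2\pi/L\). Then \(S(k)\asymp\min\{1,(|k|+L^{-1})^{2\al}\}\). We use the dual pair of norms
\[
 \|f\|_+^2=\frac1N\sum_kS(k)|\hat f(k)|^2,\qquad
 \|m\|_-^2=\frac1N\sum_kS(k)^{-1}|\hat m(k)|^2 .
\]

Let \(K=N^{\delta_0}\). A quantity is \emph{negligible} if it is \(O(K^CN^{-c})\), with exponents independent of \(\delta_0\). Only finitely many such bounds occur. We choose \(\delta_0=\delta_0(d,s)<1/d\) so small that all of them are \(O(K^{-2})\).

For each pair \(\pm k\) with \(0<|k|\le K/L\), take the functions \(\cos(k\cdot x)\) and \(\sin(k\cdot x)\), multiplied by \((2/NS(k))^{1/2}\). Call the resulting functions \(e_a\). There are \(O(K^d)\) of them, they are orthonormal for \(\|\cdot\|_+\), and \(\|e_a\|_\infty\lesssim L^{-s/2}\). Put
\[
 \eta_a(X)=\sum_ie_a(x_i),\qquad \omega_a=\|\nabla e_a\|_2^2=|k|^2\big(1+\be\hat g(k)\big).
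\]

A \emph{tilt} is a function \(W(\eta)=\sum_aW_a(\eta_a)\) in which each \(W_a\) is smooth and convex, with \(|W_a^{(j)}|\le A_jK^j\) for \(j\ge1\). The \(A_j\) are absolute constants, fixed in the proof of Lemma~\ref{lem:gauss}. We set \(H_W=H+W(\eta)\) and \(\mu_W\propto\ee^{-H_W}\), and write \(\E_W\), \(\Var_W\) accordingly. The formulas for \(\eta\), \(H\) and \(H_W\) make sense for any number of points. For a configuration \(Z\) of at most \(N\) distinct points, define \(\ell\) and \(w\) by
\[
 \ee^{-H_W(x,Z)}=\ee^{-H_W(Z)}\ell(x),\qquad
 \ee^{-H_W(x,y,Z)}=\ee^{-H_W(Z)}\ell(x)\ell(y)w(x,y).
\]
Adding one point changes \(W(\eta)\) by a negligible amount. Hence, for small \(\be\),
\begin{equation}\label{eq:w}
 w\le2,\qquad w(x,y)\ge\tfrac12\quad\text{if }|x-y|\ge1 .
\end{equation}
All estimates in this section are uniform in \(Z\) and \(W\).

\subsection{The one-site estimate}
Let \(R_\be=\be^{-1/2\al}\) be the screening length, and let \(P=p_{1/\be}\).

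\begin{lemma}\label{lem:onesite}
There are \(C,C_1,c>0\), depending only on \(d,s\), with the following property for small \(\be\). Call \(y\) \emph{sparse} if \(B(y,R_\be)\) contains at most \(C_1R_\be^d\) points of \(Z\). Then, for all \(x\),
\begin{align}
 \ell(x)&\le C\exp\Big(-c\be\sum_{y\in Z\cap B(x,R_\be)}|x-y|^{-s}\Big)\,(P*\ell)(x),\label{eq:one-a}\\
 \ell(x)&\le C\int_{\{y\text{ sparse}\}}P(x-y)\,w(x,y)\,\ell(y)\dd y,\label{eq:one-b}\\
 \int\ell&\le4\int w(x,y)\,\ell(y)\dd y .\label{eq:one-c}
\end{align}
\end{lemma}

\begin{proof}
All constants in this proof are independent of \(\be\). Comparing Fourier coefficients gives
\[
 \be(g-P*g)=c_s\be\int_0^{1/\be}p_t\dd t-\frac{c_s}N .
\]
By \eqref{eq:stable}, the integral is at least \(c|x|^{-s}\) on \(B(0,R_\be)\), and it is positive everywhere. Summing over \(Z\) yields
\[
 \log\ell(x)\le(P*\log\ell)(x)+C-c\be\sum_{y\in Z\cap B(x,R_\be)}|x-y|^{-s}.
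\]
Jensen's inequality gives \eqref{eq:one-a}.

Since \(\be R_\be^{-s}=R_\be^{-d}\), a point that is not sparse satisfies \(\ell\le C\ee^{-cC_1}P*\ell\). Also \(P*P\le CP\). So for large \(C_1\), these points contribute at most a quarter of the integral \((P*\ell)(x)\). The ball \(B(x,1)\) contributes at most \(CR_\be^{-d}(P*\ell)(x)\), by \eqref{eq:one-a} and \eqref{eq:stable}. This is also at most a quarter for small \(\be\). Now \eqref{eq:one-b} follows from \eqref{eq:one-a} and \eqref{eq:w}. Finally, \eqref{eq:one-a} gives \(\ell\le CR_\be^{-d}\int\ell\), and \eqref{eq:one-c} follows from \eqref{eq:w}.
\end{proof}

\subsection{The pair factor}

\begin{lemma}\label{lem:pair}
For small \(\be\), and with \(C=C(d,s)\), every \(m\in L^2(\T)\) with \(\int m=0\) satisfies
\begin{equation}\label{eq:pair}
 \iint(1-w)\,m\otimes m\ge\tfrac12\big(\|m\|_-^2-\|m\|_2^2\big)+\sum_aW_a''(\eta_a(Z))\langle m,e_a\rangle^2-C\be\|m\|_2^2 .
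\end{equation}
Moreover, uniformly in \(y\), we have \(\|w(\cdot,y)f\|_+\lesssim\|f\|_+\), and \(\|(1-w(\cdot,y))e_a\|_+\) is negligible.
\end{lemma}

\begin{proof}
Write \(w(x,y)=(1-b(x-y))(1-\vartheta(x,y))\), where \(b=1-\ee^{-\be g}\).

\emph{Step 1: Fourier coefficients of \(b\).}
Decompose \(\be g-b\) by a smooth dyadic partition of unity. The piece in \(|x|\le2\) has \(L^1\) norm at most \(C\be\). The piece at \(|x|\asymp t\), for \(1\le t\lesssim L\), has \(j\)-th derivatives bounded by \(C\be^2t^{-s-j}\) for \(j\le2\). Its Fourier coefficient is therefore at most \(C\be^2t^{2\al}(1+t|k|)^{-2}\). Summing over \(t\),
\begin{equation}\label{eq:bhat}
 |\hat b(k)-\be\hat g(k)|\le C(d,s)\,\be\,S(k)^{-1}\qquad\text{for all }k .
\end{equation}

\emph{Step 2: the smooth factor.}
For \(f=\sum_qf_q\ee^{\mathrm iq\cdot x}\) let \(\|f\|_A=\sum_q(1+L|q|)|f_q|\). For functions of two variables, use the product of two such weights. These are algebra norms. Since \(S(k+q)\lesssim(1+L|q|)^2S(k)\), we have \(\|ff'\|_\pm\lesssim\|f\|_A\|f'\|_\pm\). Also \(\|1\|_+\lesssim L^{s/2}\) and \(\|e_a\|_A\lesssim KL^{-s/2}\). Now
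\[
 -\log(1-\vartheta)=\sum_ae_a(x)e_a(y)\int_0^1\!\!\int_0^1W_a''\big(\eta_a(Z)+te_a(x)+t'e_a(y)\big)\dd t\dd t' .
\]
The \(A\)-norm is bounded by \(C\sum_{j\le2d+3}L^j\|\nabla^j\cdot\|_\infty\). It follows that
\[
 \|\vartheta\|_A\lesssim K^CL^{-s},\qquad
 \Big\|\vartheta-\sum_aW_a''(\eta_a(Z))\,e_a\otimes e_a\Big\|_A\lesssim K^CL^{-3s/2}.
\]
For any kernel \(\vartheta'\), expansion in Fourier series and \eqref{eq:bhat} give
\[
 \Big|\iint\vartheta'\,m\otimes m\Big|\lesssim L^s\|\vartheta'\|_A\|m\|_-^2,\qquad
 \Big|\iint b(x-y)\vartheta'\,m\otimes m\Big|\lesssim\|\vartheta'\|_A\|m\|_-^2 .
\]
Since \(1-w=b+\vartheta-b\vartheta\) and \(\|m\|_-^2-\|m\|_2^2=\be\langle m,g*m\rangle\ge0\), we obtain \eqref{eq:pair}.

\emph{Step 3: multiplication by \(b\).}
By Plancherel's theorem,
\[
 \|f\|_+^2\asymp L^{-2\al}\|f\|_2^2+\iint\frac{(f(x)-f(x'))^2}{\langle x-x'\rangle^{d+2\al}}\dd x\dd x' .
\]
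We have \(|b|+\langle x\rangle|\nabla b|\lesssim\langle x\rangle^{-s}\). For \(s<s'<\min(2s,d)\) this implies
\[
 \Gamma_b(x):=\int\frac{(b(x)-b(x'))^2}{\langle x-x'\rangle^{d+2\al}}\dd x'\lesssim\langle x\rangle^{-2\al-s'} .
\]
So \(\Gamma_b\) is bounded in \(L^1\cap L^\infty\), and \(\|b\|_+\lesssim1\). Split \(f=f_1+f_2\) into frequencies \(|k|>1\) and \(|k|\le1\). The Sobolev inequality gives \(\|f_1\|_2+\|f_2\|_{2d/s}\lesssim\|f\|_+\). By H\"older's inequality,
\[
 \|bf\|_+^2\lesssim\|f\|_+^2+\int f^2\,\Gamma_b\lesssim\|f\|_+^2 .
\]
With Step 2, this gives \(\|w(\cdot,y)f\|_+\lesssim\|f\|_+\) and \(\|1-w(\cdot,y)\|_+\lesssim1\). Hence \(\|(1-w(\cdot,y))e_a\|_+\lesssim\|e_a\|_A\), which is negligible.
\end{proof}

\section{Resampling one particle and Bochner tensorization}\label{sec:bochner}

Write \(Y=(x_2,\dots,x_N)\) and \(Z=(x_3,\dots,x_N)\). Let \(\E_i\) denote integration over \(x_i\) under \(\mu_W\), given the other particles.

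\begin{proposition}\label{prop:bochner}
There is \(\be_0(d,s)>0\) such that, for \(\be\le\be_0\), every tilt \(W\) and every symmetric \(F\in L^2(\mu_W)\),
\begin{equation}\label{eq:glauber}
 \Var_W(F)\lesssim\sum_i\E_W(F-\E_iF)^2 .
\end{equation}
Moreover, let \(f(x_1;Y)=f'(x_1;Y)+\sum_af_a(Y)e_a(x_1)\), and let \(f'\), \(f_a\) and \(f_0=f_0(Y)\) be bounded and measurable. Then
\begin{equation}\label{eq:BL}
 \Var_W(F)\lesssim\E_W\bigg[N(F-f_0-f)^2+f^2+\|f'(\cdot\,;Y)\|_+^2+\sum_af_a^2\Big(\frac1{W_a''(\eta_a(Z))}+\frac1{K^2}\Big)\bigg],
\end{equation}
where terms with \(f_a=0\) are omitted.
\end{proposition}

\begin{proof}
\emph{Step 1: the Bochner identity.}
Let \(\cG=\sum_i(1-\E_i)\), let \(G\) be bounded and symmetric, and put \(\xi_i=G-\E_iG\). With \((x,y)=(x_1,x_2)\) we can write
\[
 \dd\mu_W=\ell(x)\ell(y)w(x,y)\dd x\dd y\dd\pi(Z).
\]
Fix \(Z\). By symmetry, \(\E_2G=G_0+\varphi(x)\) and \(\E_1G=G_0+\varphi(y)\) for a single function \(\varphi\). Choose the constant \(G_0=G_0(Z)\) so that \(m=\varphi\ell\) has integral zero. Set \(\xi_{12}=G-G_0-\varphi(x)-\varphi(y)\). Then
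\[
 \xi_1=\varphi(x)+\xi_{12},\qquad\xi_2=\varphi(y)+\xi_{12}.
\]
From \(\E_W[\xi_1\varphi(y)]=\E_W[\xi_2\varphi(x)]=0\) we get \(\E_W[\xi_1\xi_2]=\E_W\xi_{12}^2-\E_W[\varphi(x)\varphi(y)]\). Since \(\int m=0\), this gives
\begin{equation}\label{eq:bochner}
 \E_W(\cG G)^2=\mathcal B+N(N-1)\int\!\dd\pi\iint(1-w)\,m\otimes m,
\end{equation}
where \(\mathcal B=N\E_W\xi_1^2+N(N-1)\E_W\xi_{12}^2\).

\emph{Step 2: absorbing the negative term.}
Let \(\mathbf 1_j\) indicate that \(x_j\) is sparse with respect to \(X\setminus\{x_1,x_j\}\). A cube of diameter less than \(R_\be\) contains at most \(C_1R_\be^d+1\) such points. Thus \(\sum_{j\ge2}P(x_1-x_j)\mathbf 1_j\le C(d,s)\) for every configuration. We apply \eqref{eq:one-b} to one factor \(\ell\) in \(\|m\|_2^2=\int\varphi^2\ell^2\). Since \(\xi_1\) is symmetric in \(x_2,\dots,x_N\) and \(P\le C(d,s)\),
\[
 N(N-1)\int\|m\|_2^2\dd\pi\le CN(N-1)\,\E_W\big[(\xi_1^2+\xi_{12}^2)P(x_1-x_2)\mathbf 1_2\big]\le C(d,s)\,\mathcal B .
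\]
Insert this and \eqref{eq:pair} into \eqref{eq:bochner}. For small \(\be\) we obtain
\begin{equation}\label{eq:coercive}
 \mathcal B+N^2\int\|m\|_W^2\dd\pi\lesssim\E_W(\cG G)^2,\qquad
 \|m\|_W^2:=\|m\|_-^2+\sum_aW_a''(\eta_a(Z))\langle m,e_a\rangle^2 .
\end{equation}
In particular \(\E_W[G\,\cG G]=N\E_W\xi_1^2\lesssim\E_W(\cG G)^2\). The operator \(\cG\) is bounded and nonnegative, and its kernel consists of the constants. The spectral theorem gives \eqref{eq:glauber}.

\emph{Step 3: duality.}
The functions \(\cG G\) are dense among symmetric functions of mean zero. So it suffices to bound \(\E_W[F\,\cG G]\) when \(\E_W(\cG G)^2=1\). We have
\[
 \E_W[F\,\cG G]=N\E_W[(F-f_0-f)\xi_1]+N\E_W[f\xi_{12}]+N\int\!\dd\pi\int\langle w(\cdot,y)f,m\rangle\,\ell(y)\dd y .
\]
By Cauchy--Schwarz and \eqref{eq:coercive}, the first two terms are controlled by the first two terms of \eqref{eq:BL}. Let \(\Theta(Y)^2\) be the sum of the last two terms inside the expectation in \eqref{eq:BL}. Write
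\[
 wf=wf'+\sum_af_ae_a-\sum_af_a(1-w)e_a .
\]
Lemma~\ref{lem:pair} gives \(|\langle w(\cdot,y)f,m\rangle|\lesssim\Theta\|m\|_W\). By \eqref{eq:coercive}, the square of the third term is at most
\[
 C\int\!\dd\pi\Big(\int\ell\Big)\int\Theta^2\ell(y)\dd y\lesssim\E_W\Theta^2,
\]
where the last step is \eqref{eq:one-c}.
\end{proof}

Taking \(f=f'=\sum_at_ae_a\) in \eqref{eq:BL} gives, for every tilt,
\begin{equation}\label{eq:cov}
 \Var_W\Big(\sum_at_a\eta_a\Big)\lesssim\sum_at_a^2 .
\end{equation}

\section{Removing crowded configurations}\label{sec:crowd}

In this section and the next, \(\be>0\) is arbitrary. Put \(\Lambda=\log N\) and \(\gamma=1/(100+100s)\). Fix a smooth \(\zeta_0\) with \(\mathbf 1_{B(0,1)}\le\zeta_0\le\mathbf 1_{B(0,2)}\). A configuration is \emph{tame} if
\[
 \mathfrak e(X):=\sup_x\sum_{i<j}\zeta_0(x_i-x)\zeta_0(x_j-x)|x_{ij}|^{-s}\le\Lambda^{1+\gamma}.
\]

\begin{proposition}\label{prop:crowd}
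There are \(\kappa=\kappa(d,s)\in(0,z)\) and a symmetric Lipschitz function \(\chi:\T^N\to[0,1]\), supported on tame configurations, such that for all \(F\),
\[
 \|F-\chi F\|^2\le\Lambda^CL^{z-\kappa/2}\cE(F)+N^{-9}\|F\|^2,\qquad
 \cE(\chi F)\le\Lambda^C\cE(F)+N^{-9}\|F\|^2 .
\]
\end{proposition}

The proof needs some notation and two lemmas.

\subsection{Scales and random eddies}
We use the scales \(R=2^{-j}L\), \(j\ge0\), with \(R^{d+2\al}\ge\Lambda^{1+\gamma}\), and call the smallest one \(R_0\). The exponent \(\kappa\) is taken small in terms of \(d,s\). Since \(R_0\to\infty\), constants can be absorbed into powers of \(R\). To each \(R\) we attach
\[
 \rho=R^{\kappa^2},\qquad h=\rho R^{1-\kappa},\qquad r\asymp R^{1-\kappa}\ \text{ with }L/r\in\mathbb N .
\]
Let \(\phi_h\) be the periodic Gaussian with \(\hat\phi_h=\ee^{-h^2|k|^2/2}\). Define
\[
 u=u_R=\phi_h*\nu,\qquad\psi_R=q_{R^z},\qquad Q=Q_R=\sup(\psi_R*u^2)\ge1 .
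\]
For a centre \(o\in\T\) and \(R\le L/2\), let
\[
 \theta(x)=R^{d-z}\int_{R^z}^{(2R)^z}q_t(x-o)\dd t,\qquad\text{so that}\qquad|\nabla|^z\theta=R^{d-z}(\psi_R-\psi_{2R})(\cdot-o).
\]
For \(R=L\) let \(\theta=1\). In both cases \(\theta\asymp R^d\psi_R(\cdot-o)\asymp(1+|x-o|/R)^{-d-z}\) and \(|\nabla\theta|\lesssim\theta/R\). Write \(v=\sqrt\theta\), \(\theta_i=\theta(x_i)\) and \(v_i=v(x_i)\).

For \(0<t\le R\), introduce the kernels
\[
 I_t(x)=t^{-2\al}|x|^{-s}(1+|x|/t)^{-2},\qquad J_t(x)=t^{-d}(1+|x|/t)^{-d-z}.
\]
They are comparable for \(|x|\gtrsim t\). Also \(J_t\lesssim I_t\), \(\int I_t\lesssim1\) and \(I_t*\theta\lesssim\theta\). Set
\[
 M=M_R=1+\sup_oR^{-d}\sum_{i\ne j}\theta_iI_r(x_{ij}).
\]
Partition \(\T\) into cubes \(\square\) of side \(r\). Let \(n_\square\) be the number of particles in \(\square\), and \(\theta_\square=\sup_\square\theta\). From \(n^2\le2n(n-1)+1\) we get
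\begin{equation}\label{eq:counts}
 r^{-d}\sum_\square\theta_\square n_\square^2\lesssim R^dM,\qquad\sum_i\theta_i\lesssim R^dM,\qquad n_\square\lesssim(rR)^{d/2}M^{1/2}.
\end{equation}
Use \(2nn'\le n^2+n'^2\), the same inequality for \(u(x)u(y)\), and \(I_t*\theta\lesssim\theta\). For \(r\le t\le R\) this gives
\begin{equation}\label{eq:schur}
\begin{gathered}
 \sum_{i\ne j}\theta_iI_t(x_{ij})\lesssim R^dM,\\
 \sum_{i,j}\theta_iJ_h(x_{ij})+\iint\theta(x)I_R(x-y)u(x)u(y)\dd x\dd y\lesssim R^dQ .
\end{gathered}
\end{equation}

We now define the eddies. Fix a nonzero radial \(\zeta_1\in C_c^\infty(B(0,\frac12))\). Shift the grid \(r\Z^d\subset\T\) by a uniform random vector. To each of its points \(y\) attach an independent antisymmetric matrix \(A_y\), with independent uniform signs above the diagonal. Put
\[
 \xi(x)=v(x)\sum_yA_y(\nabla\zeta_1)\Big(\frac{x-y}r\Big).
\]
Then \(|\xi|+r|\nabla\xi|\lesssim v\), and \(-\xi\) has the same law as \(\xi\). The covariance of \(\xi\) is \(v(x)v(x')\Sigma((x-x')/r)\), where \(\Sigma\) is supported in the unit ball and
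\[
 \hat\Sigma(q)=|\hat\zeta_1(q)|^2\big(|q|^2\Id-q\otimes q\big),\qquad q\in\R^d .
\]
We normalize \(\zeta_1\) so that \(\Sigma(0)=\Id\). The mean Hessian of \(H/\be\) along \(\xi\) is
\begin{equation}\label{eq:T}
 T_o=\E_\xi\sum_{i<j}\nabla^2g(x_{ij}):(\xi(x_i)-\xi(x_j))^{\otimes2}
 =\sum_{i\ne j}\Big[\tfrac12(v_i-v_j)^2\Delta g(x_{ij})-v_iv_jV_r(x_{ij})\Big],
\end{equation}
where \(V_r=-(\Id-\Sigma(\cdot/r)):\nabla^2g\).

\begin{definition}
A configuration is \emph{\(R\)-stable} if \(T_o>-\rho^{-d-1}R^{d-z}M\) for all \(o\) in a fixed grid of mesh \(\asymp R/\rho\). Otherwise it is \emph{\(R\)-unstable}.
\end{definition}

\subsection{Unstable configurations escape}

\begin{lemma}\label{lem:escape}
For every scale \(R\) and every \(F\),
\[
 \E\big[F^2\mathbf 1_{R\text{-unstable}}\big]\le\Lambda^3R^{z-\kappa/2}\cE(F)+N^{-10}\|F\|^2 .
\]
\end{lemma}

\begin{proof}
Fix a centre \(o\) and a dyadic number \(\bar M\ge1\). Consider the configurations with \(\bar M\le M<2\bar M\) that violate stability at \(o\). Put \(\tau=\frac\be2\rho^{-d-1}R^{d-z}\bar M\).

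\emph{Step 1: a downhill path.}
For \(|t|\le cr\), the map \(\Phi_t=\mathrm{id}+t\xi\) is a diffeomorphism of \(\T\). It preserves the ball carrying each eddy and distorts distances by at most a factor \(2\). Apply it to all particles, and set
\[
 \cH(t)=H(\Phi_tX)-\sum_i\log\det\nabla\Phi_t(x_i).
\]
We have \(|\xi(x_i)-\xi(x_j)|\lesssim(v_i+v_j)\min(1,|x_{ij}|/r)\). For \(j=2,3\), the \(j\)-th derivative of the Jacobian term is \(O(r^{-j}\sum_i\theta_i)\). Since \(r^{-2}\ll\rho^{-d-1}R^{-z}\), we find
\[
 |\cH''|+r|\cH'''|\lesssim r^{-z}R^d\bar M\ll R^{3\kappa}\tau,\qquad\E_\xi\cH''(0)\le-\tau .
\]
So there is a dyadic \(n\in[\frac12,R^{3\kappa}]\) for which \(\cH''(0)\le-n\tau\) has probability at least \(c/(n\Lambda)\). By the symmetry \(\xi\mapsto-\xi\), the same is true, with \(c\) halved, for the event
\[
 \Omega_X=\{\cH'(0)\le0,\ \cH''(0)\le-n\tau\}.
\]
Let \(\mathcal U\) be the set of configurations under consideration for which a given \(n\) works. Put \(t_0^2=60\log(N\bar M)/(n\tau)\). The lower bound on \(R\) gives
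\[
 (t_0/r)^2\lesssim\Lambda R^{-d-2\al+3\kappa}\le R^{-\gamma}.
\]
For small \(\kappa\), Taylor's formula shows that on \(\Omega_X\),
\begin{equation}\label{eq:downhill}
 \cH(t)\le\cH(0)-n\tau t^2/4,\qquad0\le t\le t_0 .
\end{equation}

\emph{Step 2: change of variables.}
We have
\[
 F(X)^2\le2F(\Phi_{t_0}X)^2+2t_0\int_0^{t_0}\Big|\sum_i\xi(x_i)\cdot\nabla_iF(\Phi_tX)\Big|^2\dd t .
\]
Integrate over \(X\in\mathcal U\) and \(\xi\in\Omega_X\), and substitute \(X'=\Phi_tX\). Since \(\ee^{-H(X')}\dd X'=\ee^{-\cH(t)}\dd X\), \eqref{eq:downhill} gives
\[
 \E[F^2\mathbf 1_{\mathcal U}]\lesssim n\Lambda\Big((N\bar M)^{-15}\|F\|^2+t_0^2\sup_{t\le t_0}\E\Big[\mathbf 1_{\mathcal U'}\,\E_\xi\Big|\sum_i\xi^t(x_i)\cdot\nabla_iF\Big|^2\Big]\Big).
\]
Here \(\xi^t=\xi\circ\Phi_t^{-1}\), and \(\mathcal U'\) is the event that every ball of radius \(r\) contains at most \(\bar n=C(rR)^{d/2}\bar M^{1/2}\) particles; see \eqref{eq:counts}.

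Given the shift of the grid, \(\xi^t\) is independent on different eddies. It satisfies \(|\xi^t|\lesssim v\), and its conditional mean is \(O(t\theta/r)\). On \(\mathcal U'\) we have \(\sum_i\theta_i\lesssim(R/r)^d\bar n\). Hence the inner expectation is at most
\[
 C\Big(\bar n+(t_0/r)^2\sum_i\theta_i\Big)\sum_i\theta_i|\nabla_iF|^2\lesssim\bar n\sum_i\theta_i|\nabla_iF|^2 .
\]
Moreover
\[
 n\Lambda t_0^2\,\bar n\lesssim\Lambda\log(N\bar M)\,\bar M^{-1/2}\rho^{d+1}R^{z-\kappa d/2}.
\]
Now sum over \(n\), \(\bar M\) and \(o\). There are at most \(N\) centres, and their weights \(\theta\) add up to \(O(\rho^d)\). Since \(\rho^{2d+1}R^{-\kappa d/2}\ll R^{-\kappa/2}\), the lemma follows.
\end{proof}

\subsection{Stable configurations have bounded density}

\begin{lemma}\label{lem:stable}
Let \(X\) be \(R\)-stable. Then \(M_R\lesssim\rho^dQ_R\). If \(R=L\) then \(Q_R\lesssim1\). If \(R\le L/2\) then \(Q_R\le(1+C\rho^{-\al})Q_{2R}\).
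\end{lemma}

\begin{proof}
Away from the origin, \(\Delta g\) is the periodization of \(sz|x|^{-d-z}\), which is the jump kernel of \(c_s|\nabla|^z\). Thus, for smooth \(f\),
\[
 [f]^2:=c_s\langle f,|\nabla|^zf\rangle=\tfrac12\iint(f(x)-f(y))^2\Delta g(x-y)\dd x\dd y .
\]
We also use
\begin{equation}\label{eq:B}
 B(x,y):=\tfrac12(v(x)-v(y))^2\Delta g(x-y)\lesssim(\theta(x)+\theta(y))R^{-z}I_R(x-y).
\end{equation}

\emph{Step 1: the bound on \(M\).}
Let \(V=-(\Id-\Sigma):\nabla^2|x|^{-s}\) on \(\R^d\). The periodization of \(r^{-d-z}V(\cdot/r)\) differs from \(V_r\) by \(O(L^{-d-z})\mathbf 1_{|x|\le r}\). Since \(\Sigma\) is isotropic and divergence free,
\[
 \Id-\Sigma(x)=c_1\big((d+1)|x|^2\Id-2x\otimes x\big)+O(|x|^4),\qquad c_1>0 .
\]
A direct computation gives
\begin{equation}\label{eq:V0}
 V(x)=c_1s(d-1)(d-s)|x|^{-s}+O(|x|^{2-s}).
\end{equation}
The leading coefficient is positive because \(s<d\). Hence \(V_r\ge r^{-z}(cI_r-CJ_r)\). Also \(R^{-z}I_R\lesssim r^{-z}(R^{-2\kappa}I_r+J_r)\) and \(J_r\lesssim\rho^dJ_h\). By \eqref{eq:T}, \eqref{eq:B} and \eqref{eq:schur},
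\[
 r^zT_o\le-c\sum_{i\ne j}\theta_iI_r(x_{ij})+C\rho^dR^dQ .
\]
Use stability and take the supremum over \(o\). This gives \(M\lesssim\rho^dQ\).

From now on, an error is \emph{small} if it is \(O(\rho^{-\al}R^{d-z}Q)\). By Step 1 this includes \(\rho^{-d-1}R^{d-z}M\). For small \(\kappa\) it also includes \(R^{-c\kappa}R^{d-z}M\), for each exponent \(c=c(d,s)\) that occurs below.

\emph{Step 2: \(V\) is positive definite.}
Since \(\Sigma\) is divergence free, \(V=-\sum_{i,j}\partial_i\partial_j\big((\Id-\Sigma)_{ij}|x|^{-s}\big)\). Therefore
\[
 \hat V(k)=\frac{c_s|k|^2}{(2\pi)^d}\int_{\R^d}\big(|k|^{-2\al}-|k-q|^{-2\al}\big)|\hat\zeta_1(q)|^2|q|^2\sin^2\angle(k,q)\dd q .
\]
In polar coordinates the angular weight is \(\sin^d\). So the angular integral is a spherical mean in \(\R^{d+2}\), where \(|k|^{-2\al}\) is strictly superharmonic. Hence \(\hat V(k)>0\) for \(k\ne0\).

The same formula shows that \(\hat V-c_s|k|^z\) is smooth and \(O(|k|^2)\) near the origin. At infinity, Taylor expansion in \(q\) gives \(\hat V=c_2|k|^{-2\al}+O(|k|^{-2\al-2})\), with the corresponding bounds on derivatives. By \eqref{eq:V0}, \(c_2>0\). In particular \(\hat V\gtrsim|k|^z\langle k\rangle^{-2}\). Treating \(|k|\le\rho^{-1/2}\) and \(|k|>\rho^{-1/2}\) separately, and using \(h/r\asymp\rho\), we get
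\begin{equation}\label{eq:symbol}
 \hat V(k)\,\ee^{-|k|^{2\al}}\ge(1-C\rho^{-\al})\,c_s|k|^z\ee^{-(h/r)^2|k|^2}.
\end{equation}

\emph{Step 3: restoring the diagonal.}
The symbol \(|k|^{2\al}\hat V-c_2\) has order \(-2\) at infinity. Near the origin its nonsmooth part is \(|k|^{2\al}\) times a smooth function that is \(O(|k|^2)\). Its kernel is therefore \(O(|x|^{-d-2-2\al})\) at infinity and \(O(|x|^{2-d})\) at the origin, with a logarithm if \(d=2\). Since \(s>d-2\), we conclude that
\[
 |\nabla|^{2\al}V=c_2\delta_0+V',\qquad|V'|\lesssim I_1 .
\]
For \(t\le1\), \eqref{eq:stable} then gives the one-sided bound
\[
 V-V*p_t=\int_0^t(c_2\delta_0+V')*p_{t'}\dd t'\ge-Ct\big(I_1+\langle x\rangle^{-d-2\al}\big).
\]
Also \(|V*p_t|\lesssim t^{-s/2\al}\). Take \(t=R^{-3\kappa}\). In the sum \(\sum_{i\ne j}v_iv_jV_r(x_{ij})\), replace \(V_r\) by the periodization of \(r^{-d-z}(V*p_t)(\cdot/r)\), and add the terms \(i=j\). By \eqref{eq:counts} and Young's inequality on the grid of cubes, the sum increases by at most
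\[
 CR^dM\big(r^dL^{-d-z}+tr^{-z}+t^{-s/2\al}r^{-d-z}\big),
\]
which is small. Plancherel's theorem and \eqref{eq:symbol} now give
\begin{equation}\label{eq:lower}
 \sum_{i\ne j}v_iv_jV_r(x_{ij})\ge(1-C\rho^{-\al})\,[\phi_h*(v\nu)]^2-\text{small}.
\end{equation}

\emph{Step 4: passing to the smoothed density.}
Write \(\phi_h*(v\nu)=vu+u'\). Then \(|u'|+h|\nabla u'|\lesssim(h/R)\,v\,(\phi_{2h}*\nu)\). Interpolation between \(L^2\) and \(H^1\) gives
\[
 [u']^2\lesssim(h/R)^{2\al}R^{d-z}Q\le\rho^{-2}R^{d-z}Q .
\]

Next let \(\mathcal I=\iint B\,u\otimes u\). By \eqref{eq:B} and \eqref{eq:schur}, \(\mathcal I\lesssim R^{d-z}Q\). Cut \(B\) smoothly at \(|x-y|\asymp l=\sqrt{hR}\). The near part is at most \(C(\theta(x)+\theta(y))(l/R)^{2\al}R^{-z}I_l(x-y)\), so its sum over \(i\ne j\) is small. The gradient of the far part is at most \(C/l\) times the right side of \eqref{eq:B}, with \(|x-y|\) replaced by \(|x-y|+l\). Convolving the far part with \(\phi_h\otimes\phi_h\) therefore changes its sum over \(i,j\) by \(O((h/l)R^{d-z}M)\), which is small. Hence
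\[
 \sum_{i\ne j}B(x_i,x_j)\le\mathcal I+\text{small}.
\]
Combining these bounds with \eqref{eq:T}, \eqref{eq:lower} and stability gives \([vu]^2-\mathcal I\le\text{small}\).

\emph{Step 5: a mean value inequality.}
Expanding the squares shows that \([vu]^2-\mathcal I=c_s\langle\theta u,|\nabla|^zu\rangle\). The pointwise identity behind the C\'ordoba--C\'ordoba inequality \cite{CC} turns the conclusion of Step 4 into
\begin{equation}\label{eq:mvi}
 c_s\int u^2|\nabla|^z\theta+\iint\theta(x)(u(x)-u(y))^2\Delta g(x-y)\dd x\dd y\le C\rho^{-\al}R^{d-z}Q .
\end{equation}
If \(R=L\), the first term vanishes. Then
\[
 Q\lesssim N^{-1}\|u\|_2^2\le1+CL^{z-d}[u]^2\le1+C\rho^{-\al}Q,
\]
so \(Q\lesssim1\).

If \(R\le L/2\), the first term of \eqref{eq:mvi} is \(c_sR^{d-z}\big((\psi_R-\psi_{2R})*u^2\big)(o)\). In particular the double integral is \(O(R^{d-z}Q)\). Now \(u_{2R}=\phi_{h'}*u\) with \(h'\asymp h\), and \(\phi_{h'}\lesssim h^z\Delta g\). By Jensen's inequality,
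\[
 \big(\psi_{2R}*(u-u_{2R})^2\big)(o)\lesssim(h/R)^zQ\le\rho^{-2}Q .
\]
Using \eqref{eq:mvi} once more,
\[
 (\psi_R*u^2)(o)\le(\psi_{2R}*u^2)(o)+C\rho^{-\al}Q\le Q_{2R}+C\rho^{-\al}Q .
\]
Passing from the grid to all centres costs a factor \(1+C/\rho\), because \(|\nabla\psi_R|\lesssim\psi_R/R\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crowd}]
Let \(C_0\) bound \(Q_L\) on \(L\)-stable configurations. Put \(\varepsilon_R=\rho^{-\al/2}\), \(\bar Q_L=C_0+1\) and \(\bar Q_R=\bar Q_{2R}+2\varepsilon_R\). The sum of the \(\varepsilon_R\) tends to zero, so \(\bar Q_R\le C_0+2\). Define
\[
 \chi_R=\min\{1,(\bar Q_R-Q_R)_+/\varepsilon_R\},\qquad\chi_*=\min\{1,(\Lambda^{1+\gamma}-\mathfrak e)_+\},\qquad\chi=\chi_*\prod_R\chi_R .
\]
Suppose \(X\) is \(R\)-stable, and that \(R=L\) or \(\chi_{2R}>0\). Then \(\chi_R=1\) by Lemma~\ref{lem:stable}. If \(X\) is \(R_0\)-stable and \(\chi_{R_0}>0\), then at the scale \(R_0\),
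\[
 \mathfrak e\lesssim r^{2\al}R_0^dM\lesssim\rho^dR_0^{-2\al\kappa}\Lambda^{1+\gamma}\ll\Lambda^{1+\gamma},
\]
so \(\chi_*=1\). Thus \(\chi<1\) forces instability at some scale, and Lemma~\ref{lem:escape} gives the first bound.

Almost everywhere on \(\{\chi>0\}\), \(\nabla\chi_R\) vanishes unless \(X\) is \(R\)-unstable, and \(\nabla\chi_*\) vanishes unless \(X\) is \(R_0\)-unstable. On this set \(|\nabla\chi_*|\le\Lambda^C\). Also \(\phi_{2h}*\nu\lesssim(R/h)^{d/2}\) there, so
\[
 |\nabla\chi_R|^2\lesssim\varepsilon_R^{-2}h^{-2}\sup_o\int(\phi_{2h}*\nu)\,\psi_R(\cdot-o)^2u^2\lesssim\varepsilon_R^{-2}h^{-2}(R/h)^{d/2}R^{-d}\le R^{-2}.
\]
Since \(z<2\) and \(R_0\le\Lambda\), Lemma~\ref{lem:escape} gives the second bound.
\end{proof}

\section{Moving one particle}\label{sec:move}

This section produces the function \(f\) to be inserted in \eqref{eq:BL}.

\begin{proposition}\label{prop:move}
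For every \(F\) there are a symmetric Lipschitz function \(F_*\) and bounded functions \(f_0(Y)\), \(f(x_1;Y)\), with \(\int f(x;Y)\dd x=0\), such that
\begin{gather*}
 \|F-F_*\|^2\le L^{z-\kappa/2+o(1)}\cE(F)+N^{-7}\|F\|^2,\\
 \E\big[N(F_*-f_0-f)^2+f^2+\|\nabla f(\cdot\,;Y)\|_2^2\big]\le N^{o(1)}\cE(F)+N^{-7}\|F\|^2 .
\end{gather*}
The \(o(1)\) terms do not depend on \(F\).
\end{proposition}

Put \(\Xi=\Lambda^{1-\gamma}\), and write \(A\preceq A'\) if \(A\le\ee^{C\Xi}A'\). Fix a smooth radial probability density \(\phi\) supported in the unit ball. For a configuration \(Y\) let
\[
 U^\sharp=\be\sum_{y\in Y}g(\cdot-y),\qquad U=U_Y=\phi*U^\sharp,\qquad D=\min\{U^+-U,\ U-U^-\},
\]
where \(U^+=\max U\) and \(U^-=\min U\). In this section we write \(\dd\mu=\ee^{-U^\sharp(x)}\dd x\dd\pi(Y)\), with \(x=x_1\).

If \(Y\) is tame, a ball of radius \(t\le1\) contains at most \(n(t)=C+C(\Lambda^{1+\gamma}t^s)^{1/2}\) of its points. In particular \(n(1)\le n_1:=\Lambda^{0.51}\). We have \(|\nabla^j(\phi*g)|\lesssim\langle x\rangle^{-s-j}\) and \(-C\langle x\rangle^{-s-2}\le g-\phi*g\le CI_1\). Since \(s+2>d\), it follows for tame \(Y\) that
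\begin{equation}\label{eq:U}
 |\nabla^2U|\lesssim n_1,\qquad|\nabla U|^2\lesssim n_1D,\qquad U^\sharp\ge U-Cn_1,\qquad\int_{B(x,1)}|U^\sharp-U|\lesssim n_1 .
\end{equation}
The second bound follows from the first by Taylor's formula.

\subsection{The cavity}
Let \(l=\Lambda^{-0.8/s}\) and \(l_0=l\Lambda^{-2\gamma}\). For \(0\le t\le l_0\), push the other particles away from \(x\) by
\[
 \Psi_t^x(y)=y+t\Big(1-\frac{|y-x|}l\Big)_+\frac{y-x}{|y-x|}.
\]
Set \(\tilde F(x,Y)=F(x,\Psi^x_{l_0}Y)\). With \(p=1\) if \(d=2\) and \(p=2\) if \(d\ge3\), define
\[
 \cD(Y)=\int_\T\|\nabla_x\tilde F(\cdot,Y)\|_{L^p(B(x',1))}^2\dd x' .
\]

\begin{lemma}\label{lem:cavity}
For every \(F\),
\begin{equation}\label{eq:cavity}
 N\int_{\mathrm{tame}}\Big(\int\ee^{-U^\sharp-D}(F-\tilde F)^2\dd x+\ee^{-U^+}\cD\Big)\dd\pi(Y)\preceq\cE(F).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: energy.}
At most \(n(l)\le\Lambda^{0.11}\) particles move. The map \(\Psi_t^x\) increases distances to \(x\), and its radial derivative is at least \(1-\Lambda^{-2\gamma}\). By the law of cosines, it multiplies every distance by at least \(1-\Lambda^{-2\gamma}\). So the energy of the pairs of \(Y\) inside \(B(x,1)\) grows by \(O(\Lambda^{-2\gamma}\Lambda^{1+\gamma})=O(\Xi)\).

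On \(B(x,l)\), the potential of the particles outside \(B(x,1)\) has gradient \(\nabla U(x)+O(n_1)\). By \eqref{eq:U}, their interaction with the moved particles grows by at most
\[
 Cn(l)\big(\sqrt{n_1D(x)}+n_1\big)\le D(x)+\Xi .
\]
The potential at \(x\) does not increase with \(t\), up to \(o(1)\). At \(t=l_0\) all particles are at distance at least \(l_0\) from \(x\). Summing over dyadic shells, the potential at \(x\) is then at most
\[
 U(x)+Cn_1+Cl_0^{-s}+C(\Lambda^{1+\gamma}l_0^{-s})^{1/2}\le U(x)+\Xi,
\]
because \(l_0^{-s}\le\Lambda^{0.82}\). Since \(U+D\le U^+\), we have shown that
\begin{equation}\label{eq:cav-energy}
 H(x,\Psi_t^xY)\le H(Y)+U^\sharp(x)+D(x)+C\Xi,\qquad H(x,\Psi_{l_0}^xY)\le H(Y)+U^++C\Xi .
\end{equation}

\emph{Step 2: change of variables.}
The map \(Y\mapsto\Psi_t^xY\) is injective, with Jacobian at least \(2^{-n(l)}\). Let \(\Theta=\max\{1,l_0/\operatorname{dist}(x,Y)\}\). At \(t=l_0\) the Jacobian is at least \(2^{-n(l)}\Theta^{d-1}\). Put \(\mathcal N(X)=\sum_{j:|x_j-x_1|\le l}|\nabla_jF|^2\), including \(j=1\). The chain rule gives
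\[
 (F-\tilde F)^2\preceq\int_0^{l_0}\mathcal N(x,\Psi_t^xY)\dd t,\qquad|\nabla_x\tilde F|^2\preceq\Theta^2\,\mathcal N(x,\Psi_{l_0}^xY).
\]
The images lie in the symmetric event \(\mathcal U\) that every unit ball contains at most \(Cn_1\) particles. By exchangeability, \(N\E[\mathcal N\mathbf 1_{\mathcal U}]\lesssim n_1\cE(F)\).

With \eqref{eq:cav-energy}, this proves \eqref{eq:cavity} with \(\int\Theta^{d-3}|\nabla_x\tilde F|^2\dd x\) in place of \(\cD\). For \(d\ge3\) we are done. For \(d=2\), apply Cauchy--Schwarz on each unit ball \(B\), where \(\int_B\Theta\lesssim n_1\).
\end{proof}

The function \(\tilde F(\cdot,Y)\) is bounded and its gradient is \(O(\Theta)\), so it lies in \(W^{1,p}\). On unit balls this space embeds in \(L^2\). The local Poincar\'e--Sobolev inequality gives
\begin{equation}\label{eq:mollify}
 \|\tilde F-\phi*\tilde F\|_2^2+\|\nabla\phi*\tilde F\|_2^2+\|\nabla\phi*\tilde F\|_\infty^2\lesssim\cD .
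\end{equation}
Since \(d\ge2\), the averages of \(\phi*\tilde F\) on concentric balls of radii \(t\ge1\) and \(2t\) differ by \(O(\cD^{1/2})\). Thus \(\osc(\phi*\tilde F)\lesssim\Lambda\cD^{1/2}\). For any unit ball \(B\) and any set \(A\subset\T\) with \(|A|\ge|B|/2\), it follows that
\begin{equation}\label{eq:transfer}
 \int_B\tilde F^2\lesssim\int_A\tilde F^2+\Lambda^2\cD .
\end{equation}

\subsection{Large oscillations of the potential}
A particle near the maximum of \(U\) can travel anywhere without meeting a barrier. The next lemma uses this to remove configurations whose potential oscillates strongly.

\begin{lemma}\label{lem:osc}
Let \(t_*=\Lambda^{1-\gamma/2}\). If \(F\) is supported on tame configurations, then
\[
 \E\big[F^2\mathbf 1_{\osc U_X\ge t_*}\big]\le\ee^{C\Xi}\cE(F)+N^{-10}\|F\|^2 .
\]
\end{lemma}

\begin{proof}
Let \(\mathcal F(t)=\E[F^2\mathbf 1_{\osc U_X\ge t}]\). We show that
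\begin{equation}\label{eq:layer}
 \mathcal F(t)\preceq\cE(F)+\ee^{-t}\mathcal F(t-C),\qquad t\ge0 .
\end{equation}
Since \(t_*\gg\Xi\), iterating \(\lfloor\Lambda^{1/2}\rfloor\) times from \(t=t_*\) proves the lemma.

Let \(\sigma_Y^\pm\) be the probability density proportional to \(\exp(\pm\Lambda^\gamma U_Y)\). Let \(\bar\sigma_Y^\pm\) be its restriction to \(\{|U-U^\pm|\le3\Xi\}\). For tame \(Y\), \eqref{eq:U} gives \(\sigma^\pm-\bar\sigma^\pm\le N^{-2}\). It also gives \(|U-U^\pm|\lesssim\Xi\), and hence \(D\lesssim\Xi\), within distance one of the support of \(\bar\sigma^\pm\). Removing a particle changes \(U\) by \(O(1)\), and so changes \(\sigma^\pm\) by a factor \(\ee^{O(\Lambda^\gamma)}\).

We have \(|\nabla|^{2\al}U_X=c_s\be(\phi*\nu-1)\). Since \(\sigma_X^+\) is an increasing function of \(U_X\) and \(2\al<2\), we have \(\langle\sigma_X^+,|\nabla|^{2\al}U_X\rangle\ge0\). This says that \(\sum_i(\phi*\sigma_X^+)(x_i)\ge1\). For tame \(X\), therefore,
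\[
 1\preceq\sum_i(\phi*\bar\sigma^+_{X\setminus x_i})(x_i).
\]
Let \(\mathcal Y\) be the set of tame \(Y\) with \(\osc U_Y\ge t-C\). By exchangeability, \eqref{eq:U} and Lemma~\ref{lem:cavity},
\[
 \mathcal F(t)\preceq N\int_{\mathcal Y}\!\dd\pi\int(\phi*\bar\sigma^+)\,\ee^{-U^\sharp}F^2\dd x
 \preceq\cE(F)+N\int_{\mathcal Y}\ee^{-U^+}\sup_B\int_B\tilde F^2\dd x\dd\pi,
\]
where \(B\) ranges over unit balls.

Let \(x'\) lie in the support of \(\bar\sigma^-\). By \eqref{eq:U} and Markov's inequality, \(U^\sharp\le U^-+C\Xi\) on at least half of \(B(x',1)\). So \eqref{eq:transfer} gives, for \(Y\in\mathcal Y\),
\[
 \ee^{-U^+}\sup_B\int_B\tilde F^2\preceq\ee^{-U^+}\cD+\ee^{-t}\int_{B(x',1)}\ee^{-U^\sharp}\big(F^2+(F-\tilde F)^2\big).
\]
Average over \(x'\) with the weight \(\bar\sigma^-\), whose mass is at least \(\frac12\). Lemma~\ref{lem:cavity} and exchangeability give
\[
 \mathcal F(t)\preceq\cE(F)+\ee^{-t}\,\E\Big[F^2\mathbf 1_{\osc U_X\ge t-C}\sum_i\int_{B(x_i,1)}\sigma_X^-\Big].
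\]
The last sum is at most \(n_1\) on the support of \(F\). This proves \eqref{eq:layer}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Let \(\chi'=\min\{1,(t_*+1-\osc U_X)_+\}\) and \(F_*=\chi'\chi F\). On tame configurations,
\[
 |\nabla\chi'|^2\lesssim\sup_x\sum_i\langle x-x_i\rangle^{-2s-2}\lesssim n_1 .
\]
Apply Proposition~\ref{prop:crowd} to \(F\), and Lemma~\ref{lem:osc} to \(\chi F\). This gives the first claim, together with
\[
 \cE(F_*)\le N^{o(1)}\cE(F)+N^{-8}\|F\|^2 .
\]
If \(Y\) is tame and \(\osc U_Y\le2t_*\), define \(f_0\) and the mean-zero function \(f\) by \(f_0+f=\phi*\tilde F_*(\cdot,Y)\). For all other \(Y\) we have \(F_*(\cdot,Y)=0\), and we set \(f_0=f=0\).

In the first case \(\ee^{D}\le N^{o(1)}\) and \(\ee^{-U^\sharp}\le N^{o(1)}\ee^{-U^+}\). Also \(\|f\|_2^2\le L^2\|\nabla f\|_2^2\le N\|\nabla f\|_2^2\). The second claim now follows from \eqref{eq:mollify} and Lemma~\ref{lem:cavity}, applied to \(F_*\).
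\end{proof}

\section{Many-particle proof}\label{sec:proof}

From now on \(\be\le\be_0\).

\subsection{The density modes are approximate eigenfunctions}
Define \(\epsilon_a\) and \(\epsilon_{aa'}\) by
\begin{equation}\label{eq:eps}
 \cL\eta_a=\omega_a(\eta_a+\epsilon_a),\qquad\nabla\eta_a\cdot\nabla\eta_{a'}=\omega_a(\delta_{aa'}+\epsilon_{aa'}).
\end{equation}

\begin{lemma}\label{lem:eps}
The norms of \(\epsilon_a\) and \(\epsilon_{aa'}\) in \(L^2(\mu_W)\) are negligible, uniformly over all tilts.
\end{lemma}

\begin{proof}
\emph{Step 1: linear statistics.}
For \(0\le t\le1\), \(tW\) is a tilt. By \eqref{eq:cov}, \(\Var_{tW}(W(\eta))\lesssim K^C\). Differentiating \(\E_{tW}G\) in \(t\) therefore gives
\begin{equation}\label{eq:shift}
 |\E_WG-\E G|\lesssim K^C\sup_{0\le t\le1}\Var_{tW}(G)^{1/2}.
\end{equation}
Let \(B\) be a ball of radius at least one, possibly all of \(\T\), and let \(|f|\le\mathbf 1_B\). We claim that for each fixed \(p\),
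\begin{equation}\label{eq:linear}
 \Big\|\sum_if(x_i)-\int f\Big\|_{L^p(\mu_W)}\le C_pK^C|B|^{1/2}.
\end{equation}
Let \(G=\sum_if(x_i)-\E_W\sum_if(x_i)\). By \eqref{eq:glauber},
\[
 \Var_W(G^n)\le C_n\,\E_W\big[\nu(B)(1+|G|)^{2n-2}\big].
\]
H\"older's inequality and induction over \(n=1,2,4,\dots\) give \(\|G\|_{2n}\le C_n(1+\|\nu(B)\|_n^{1/2})\). The case \(f=\mathbf 1_B\) shows that \(\|\nu(B)\|_n\le C_n(1+\E_W\nu(B))\). By translation invariance, \(\E\sum_if(x_i)=\int f\). So \eqref{eq:shift} gives first \(\sup_W\E_W\nu(B)\lesssim K^C|B|\), and then \eqref{eq:linear}.

The function \(\nabla e_a\cdot\nabla e_{a'}/\omega_a\) is \(O(K^C/N)\), and its integral is \(\delta_{aa'}\). So \eqref{eq:linear} gives \(\|\epsilon_{aa'}\|_2\lesssim K^CN^{-1/2}\).

\emph{Step 2: the remainder \(\epsilon_a\).}
Let \(k\) be the frequency of \(e_a\), and put
\[
 \mathsf h(x,y)=\be\,(\nabla e_a(x)-\nabla e_a(y))\cdot\nabla g(x-y).
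\]
Integration by parts gives \(\int\mathsf h(x,y)\dd y=\be\hat g(k)|k|^2e_a(x)\). Hence
\[
 \omega_a\epsilon_a=\sum_{i<j}\mathsf h(x_i,x_j)-\sum_i\int\mathsf h(x_i,y)\dd y .
\]
Write \(\mathsf h=|k|^2\|e_a\|_\infty\mathsf h_0\), so that \(|\nabla_x^j\mathsf h_0|\lesssim|x-y|^{-s-j}\) for \(j=0,1\). Since \(N|k|^4\|e_a\|_\infty^2/\omega_a^2=2S(k)\), \eqref{eq:glauber} gives
\[
 \Var_W(\epsilon_a)\lesssim S(k)\,\E_W\Big(\sum_{j\ge2}\mathsf h_0(x_1,x_j)-\int\mathsf h_0(x_1,y)\dd y\Big)^2 .
\]
Decompose \(\mathsf h_0\) smoothly and dyadically in \(|x-y|\). Integrating \eqref{eq:one-a} over \(x\) shows that \(\sum_{j\ge2}|x_{1j}|^{-s}\mathbf 1_{|x_{1j}|\le2}\) has a bounded exponential moment. So the piece in \(|x-y|\le2\) contributes \(O(1)\).

For the piece at distance \(t\ge1\), replace \(x_1\) by a deterministic point \(x\) and sum over all particles. By \eqref{eq:linear}, the resulting random function of \(x\), and its gradient, have \(L^p(\mu_W)\) norms \(O(K^Ct^{d/2-s})\). For \(p>d\), Morrey's inequality on unit balls bounds its supremum over \(x\) by \(CN^{1/p}K^Ct^{d/2-s}\) in \(L^p(\mu_W)\). Altogether,
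\[
 \Var_W(\epsilon_a)\lesssim K^CN^{2/p}\Lambda^2L^{-2\al}\max\{1,L^{d-2s}\}=K^CN^{2/p}\Lambda^2\max\{L^{-2\al},L^{-s}\}.
\]
This is negligible for large \(p\). Translation invariance gives \(\E\epsilon_a=0\), and \eqref{eq:shift} completes the proof.
\end{proof}

\subsection{A noisy observation of the modes}
Let \(X\sim\mu\). Let \((\zeta_a)\) be independent variables with density proportional to \(\ee^{-\langle t\rangle}\), and let \((\mathsf g_a)\) be standard Gaussians, all independent of each other and of \(X\). We observe
\[
 \mathbf y=\eta(X)+\zeta/K .
\]
Given \(\mathbf y\), the law of \(X\) is \(\mu_W\) with \(W_a(t)=\langle K(\mathbf y_a-t)\rangle\).

\begin{lemma}\label{lem:gauss}
The ratio of the densities of \(\mathbf y\) and \(\mathsf g+\zeta/K\) differs from one by a negligible amount, uniformly on the whole space.
\end{lemma}

\begin{proof}
Fix a value of \(\mathbf y\). Let \(\varphi_t\) be the image of \(\varphi_0=\ee^{-W}\) under the Ornstein--Uhlenbeck semigroup with generator \(\sum_a(\partial_a^2-\eta_a\partial_a)\). It is a product of functions of one variable. Each factor is log-concave by Pr\'ekopa's theorem \cite{Pre}, and Mehler's formula gives \(|\partial_a^j\varphi_t|\le C_j(\ee^{-t}K)^j\varphi_t\) with absolute constants \(C_j\). We fix the constants \(A_j\) so that \(-\log\varphi_t\) is a tilt for every \(t\ge0\).

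Integration by parts and \eqref{eq:eps} give
\[
 \frac{\mathrm d}{\mathrm dt}\E\varphi_t(\eta)=\sum_a\E[\epsilon_a\,\partial_a\varphi_t]-\sum_{a,a'}\E[\epsilon_{aa'}\,\partial_a\partial_{a'}\varphi_t].
\]
By Lemma~\ref{lem:eps}, this is at most \(\ee^{-t}\E\varphi_t(\eta)\) times a negligible quantity in absolute value. Integrating over \(t\in(0,\infty)\) shows that \(\log\E\varphi_0(\eta)-\log\E\varphi_0(\mathsf g)\) is negligible. This is the claim.
\end{proof}

\begin{lemma}\label{lem:slow}
There is \(c=c(d,s)>0\) such that, for every \(F\),
\begin{equation}\label{eq:slow}
 \E\Var(F\mid\mathbf y)\le N^{-c}\big(L^z\cE(F)+\|F\|^2\big).
\end{equation}
Moreover, let \(\bar F(\mathbf y)=\E[F\mid\mathbf y]\), and let \(\tilde\omega_a=\min\{\omega_a,A\omega_*\}\) for some \(A\ge1\). Then
\begin{equation}\label{eq:grad}
 \Big(\sum_a\tilde\omega_a\E(\partial_a\bar F)^2\Big)^{1/2}\le(1+N^{-c})\,\cE(F)^{1/2}+C\big(A\omega_*\,\E\Var(F\mid\mathbf y)\big)^{1/2}.
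\end{equation}
\end{lemma}

\begin{proof}
Take \(F_*,f_0,f\) from Proposition~\ref{prop:move}. Write \(f=f'+\sum_af_ae_a\), where \(f'\) contains the frequencies \(|k|>K/L\). Since \(S(k)\lesssim|k|^{2-z}\) for \(k\ne0\),
\[
 \|f'\|_+^2\lesssim(L/K)^z\|\nabla f\|_2^2,\qquad\sum_af_a^2\lesssim L^z\|\nabla f\|_2^2 .
\]
Apply \eqref{eq:BL} to \(F_*\) under the conditional law, and average over \(\mathbf y\). We have \(1/W_a''(\eta_a(Z))\lesssim K^{-2}\langle\zeta_a\rangle^3\), and \(\zeta\) is independent of \(X\). Hence
\[
 \E\Var(F_*\mid\mathbf y)\lesssim(L/K)^z\big(N^{o(1)}\cE(F)+N^{-7}\|F\|^2\big).
\]
Together with the bound on \(\|F-F_*\|\), this proves \eqref{eq:slow}.

For the second claim, note that \(\partial_a\bar F=\Cov_W(F,W_a'(\eta_a))\). Integration by parts under \(\mu_W\) gives
\[
 \omega_a^{-1}\E_W[\nabla F\cdot\nabla\eta_a]=\partial_a\bar F+\Cov_W\Big(F,\ \eta_a+\epsilon_a+\sum_{a'}\epsilon_{aa'}W_{a'}'\Big).
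\]
By \eqref{eq:cov} and Lemma~\ref{lem:eps}, the squares of the last covariances sum to \(O(\Var_WF)\). By the same lemma, the Gram matrix of the vector fields \(\omega_a^{-1/2}\nabla\eta_a\) in \(L^2(\mu_W)\) differs negligibly from the identity. Thus
\[
 \sum_a\omega_a^{-1}\big(\E_W[\nabla F\cdot\nabla\eta_a]\big)^2\le(1+N^{-c})\,\E_W|\nabla F|^2 .
\]
Averaging over \(\mathbf y\) and using the triangle inequality gives \eqref{eq:grad}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix \(j\). Constants may now depend on \(j\), but the exponents \(c\) do not. A mode of frequency \(2\pi q/L\) has \(\omega_a\ge\omega_*|q|^z\). For bounded \(q\) it has \(\omega_a=\omega_*(|q|^z+O(L^{-2\al}))\).

\emph{Upper bound.}
By Lemma~\ref{lem:gauss} and the relation \(\eta=\mathbf y-\zeta/K\), each fixed moment of \(\eta\) equals the Gaussian one up to \(O(N^{-c})\). Let \(F_0,\dots,F_j\) be the products of normalized Hermite polynomials in the \(\eta_a\) whose degrees \((n_q)\) correspond to \(E_0,\dots,E_j\). By Lemma~\ref{lem:eps},
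\begin{equation}\label{eq:hermite}
 \E[F_iF_{i'}]=\delta_{ii'}+O(N^{-c}),\qquad\E[\nabla F_i\cdot\nabla F_{i'}]=\omega_*\big(E_i\delta_{ii'}+O(N^{-c})\big).
\end{equation}
The min--max principle gives \(\lambda_j\le\omega_*(E_j+O(N^{-c}))\).

\emph{Lower bound.}
Choose a space of symmetric Lipschitz functions, of dimension \(j+1\), on which \(\cE(F)\le(\lambda_j+\omega_*/N)\|F\|^2\). By the upper bound, \(L^z\cE(F)\lesssim\|F\|^2\) on this space. Apply Lemma~\ref{lem:slow} with \(A=E_j+1\). We get
\[
 \E\bar F^2\ge(1-CN^{-c})\|F\|^2,\qquad\sum_a\tilde\omega_a\E(\partial_a\bar F)^2\le(\lambda_j+CN^{-c}\omega_*)\|F\|^2 .
\]
By Lemma~\ref{lem:gauss}, both bounds remain true when \(\bar F\) is evaluated at \(\mathsf g+\zeta/K\) instead of \(\mathbf y\). The functions \(G(\mathsf g,\zeta)=\bar F(\mathsf g+\zeta/K)\) therefore form a space of dimension \(j+1\). Since \(\partial_{\zeta_a}G=K^{-1}\partial_{\mathsf g_a}G\), on this space we have
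\begin{equation}\label{eq:product}
 \sum_a\tilde\omega_a\,\E\big[(\partial_{\mathsf g_a}G)^2+K(\partial_{\zeta_a}G)^2\big]\le(\lambda_j+CN^{-c}\omega_*)\,\E G^2 .
\end{equation}
The left side is a sum of one-dimensional Dirichlet forms on a product space. The law of \(\zeta_a\) is a bounded perturbation of the two-sided exponential law, so it has a spectral gap. Hence the spectrum of this form below a constant multiple of \(K\omega_*\) consists exactly of the sums \(\sum_an_a\tilde\omega_a\), with nonnegative integers \(n_a\). By the choice of \(A\), its \(j\)-th min--max value is at least \(\omega_*E_j\). Comparing with \eqref{eq:product} gives \(\lambda_j\ge\omega_*(E_j-CN^{-c})\).
\end{proof}

\begin{remark}[Eigenfunctions]
Since \(E_j\to\infty\), each \(\lambda_j\) lies below the essential spectrum for large \(N\), and is an eigenvalue. Suppose \(E_j<E_{j+1}\), and let \(\Pi\) be the spectral projection for \(\lambda_0,\dots,\lambda_j\). Any orthonormal \(F_0,\dots,F_j\) satisfy
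\[
 \sum_{i\le j}\big(\cE(F_i)-\lambda_i\big)\ge(\lambda_{j+1}-\lambda_j)\sum_{i\le j}\|F_i-\Pi F_i\|^2 .
\]
By \eqref{eq:hermite} and the theorem, the range of \(\Pi\) is therefore spanned by Hermite polynomials in the density modes, up to an error \(O(N^{-c})\) in \(L^2(\mu)\).
\end{remark}

\begin{remark}[Constants and scope]
Smallness of \(\be\) enters only through Sections~\ref{sec:onesite} and~\ref{sec:bochner}, and we have not tried to optimize \(\be_0\) or \(\delta\). Some restriction on \(\be\) is expected, because a crystal would have additional slow modes. We do not treat low temperatures, confined gases in \(\R^d\), or the logarithmic Sobolev inequality.
\end{remark}

\end{document}
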